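\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Pc}{\mathcal P_{\mathrm c}}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Uniqueness and Global Attraction of Equilibria\\ of Power-Law Interaction Energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
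We study the interaction energy with kernel $|x|^a/a-|x|^b/b$ on $\R^d$, $d\ge2$, where the repulsion is at least Newtonian, $-d<b\le 2-d<a$.
Existing proofs that its minimizer is unique rely on convexity under linear interpolation and need $a$ to lie in, or close to, the interval $[2,4]$.
We prove uniqueness up to translations and radial symmetry in the whole range, and for $a>0$ also under a density constraint.
Moreover, every steady state with a bounded, compactly supported density and a regular potential is this minimizer.
For Newtonian repulsion and $a\ge0$, we deduce that the Wasserstein gradient flow converges to it, up to translations, from every bounded and compactly supported initial density.
This confirms a conjecture of Fetecau, Huang and Kolokolnikov.
The proofs rest on a curve which splits a measure into layers by equilibrium problems with external fields and lets every layer explode towards a sphere.
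The energy is convex and nonincreasing along this curve.
\end{abstract}

\section{Introduction}

Particles that repel each other at short distances and attract each other at long distances are a basic model of swarming and self-assembly.
In the continuum description, a probability measure $\rho$ on $\R^d$ has the interaction energy
\begin{equation}\label{eq:energy}
\E(\rho)\coloneqq\frac12\iint K(x-y)\d\rho(x)\d\rho(y),\qquad
K(x)\coloneqq\frac{|x|^a}{a}-\frac{|x|^b}{b},
\end{equation}
where $|x|^0/0$ stands for $\log|x|$.
The Wasserstein gradient flow of $\E$ is the aggregation equation
\begin{equation}\label{eq:flow}
\partial_t\rho_t+\nabla\cdot(\rho_tv_t)=0,\qquad v_t=-\nabla K*\rho_t .
\end{equation}
For weak repulsion, the equilibria need not inherit the symmetry of the kernel and may, for instance, sit on the vertices of a simplex \cite{LM}.
We are concerned with Newtonian or stronger repulsion,
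\begin{equation}\label{eq:range}
d\ge2,\qquad -d<b\le2-d<a .
\end{equation}

For $b=2-d$ and $a\ge2$, Fetecau, Huang and Kolokolnikov \cite{FHK} found an equilibrium supported on a ball and conjectured from simulations that it attracts all solutions of \eqref{eq:flow}.
Fetecau and Huang \cite{FH} extended the construction and the numerical evidence to $a>2-d$.
Their uniqueness result assumes that the support is a ball.
Convergence was proved for $a=2$ by Bertozzi, Laurent and L\'eger \cite{BLL}, in which case the attraction reduces to a fixed external field.
For recent results with a quadratic field and stronger repulsion, see \cite{CGPS}.
Shu and Tadmor \cite{ST} showed that the steady state remains unique for small perturbations of the quadratic attraction.

Much is missing even for global minimizers.
For $2\le a\le4$, the energy is strictly convex under linear interpolation once the barycenter is fixed.
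This yields uniqueness and radial symmetry, see Lopes \cite{Lopes} and also \cite{CS,FM}.
Shu \cite{Shu} extended uniqueness to exponents slightly below $2$ and slightly above $4$.
The same questions arise in the flocking model, where an upper bound is imposed on the density \cite{BCT,FL18}.
There, minimizers are known to be balls if the mass is large and $b>1-d$ \cite{FL21}.
As far as we know, uniqueness and symmetry were open for general $a$ in both models.

The usual substitute for linear convexity is convexity along Wasserstein geodesics \cite{McCann}.
For repulsive Riesz kernels, it holds on the line but fails in higher dimensions.
Hertrich, Gr\"af, Beinert and Steidl \cite{HGBS} nevertheless determined steepest descent flows of such energies starting at a Dirac measure.
They identified the direction of descent with an equilibrium measure in an external field, and showed that the particle explodes by dilations of this measure.
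In a similar spirit, we construct a descent curve starting at an \emph{arbitrary} bounded density.
Equilibrium problems with external fields split the density into layers.
Each layer explodes along the field lines of its own Newtonian potential, and a common dilation is divided out.
The resulting curve keeps the Newtonian energy constant and ends at a radial measure.
Along it, $\E$ is convex, because $K$ is subharmonic away from the origin.

In the whole range \eqref{eq:range}, this shows that the minimizer of $\E$ is radial and unique up to translations (Theorem~\ref{thm:min}), and that there is no other steady state in the sense of Definition~\ref{def:steady} (Theorem~\ref{thm:steady}).
The first statement also holds in the flocking model, for every $a>0$ and every mass.
For $b=2-d$ and $a\ge0$, all bounded, compactly supported solutions of \eqref{eq:flow} converge to the minimizer up to translations (Theorem~\ref{thm:flow}).
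This contains the range of \cite{FHK} and, in the plane, that of \cite{FH}.
For $d\ge3$ and $2-d<a<0$, we obtain convergence only under the assumption that the supports stay bounded.
We do not treat the dynamics for $b<2-d$.

Several ingredients have predecessors.
The layer decomposition is a discrete form of the Buyarov--Rakhmanov formula \cite{BR}, obtained from constrained energy problems as in \cite{DS}.
The relations \eqref{eq:donaldson} below are the subsolution form of Donaldson's geodesic equation, whose connection with level sets of harmonic functions is explained in \cite{Don}.
For other monotone quantities along such level sets, see \cite{AM}.
Riesz energies of different orders are also compared in the capacity ratio problems of \cite{CL,Deng}, whose results we do not use.

\paragraph{Outline of the paper}
Section~\ref{sec:prelim} recalls Newtonian potentials and expresses $\E$ by truncated Newtonian energies.
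In Section~\ref{sec:explosion}, we introduce the explosion of a measure and the layer decomposition.
They are combined into descent curves in Section~\ref{sec:descent}.
Minimizers are treated in Section~\ref{sec:min}, steady states in Section~\ref{sec:steady}, and the gradient flow in Section~\ref{sec:flow}.
The longer proofs are collected in the appendices.

\section{Preliminaries}\label{sec:prelim}

We assume \eqref{eq:range} throughout.
Let $\Pc$ be the set of compactly supported probability measures on $\R^d$.
We identify a measure with its density if it has one.
Further, $B_R$ is the closed ball of radius $R$ around the origin, $\sigma_r$ is the uniform probability measure on $\partial B_r$, and $\omega\coloneqq|\mathbb S^{d-1}|$.
We set $\Var(\mu)\coloneqq\frac12\iint|x-y|^2\d\mu\d\mu$.
By $\zeta_\eps$ we denote a smooth radial probability density supported in $B_\eps$, obtained by rescaling a fixed one.

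\paragraph{Newtonian Potentials}
Let $k_s(x)\coloneqq|x|^s/s$ and $k_0(x)\coloneqq\log|x|$, so that $K=k_a-k_b$.
The Newtonian kernel $G\coloneqq-k_{2-d}$ fulfills $-\Delta G=\omega\delta_0$.
We also write $G(r)$ for its radial profile.
It has the derivative $-r^{1-d}$ and the range $\Lambda=(0,\infty)$ if $d\ge3$, and $\Lambda=\R$ if $d=2$.
For $\mu,\nu\in\Pc$ and $c\in\Lambda$, we define
\[
U^\mu\coloneqq G*\mu,\qquad I(\mu,\nu)\coloneqq\int U^\mu\d\nu,\qquad
J_c(\mu,\nu)\coloneqq\iint\min\{G(x-y),c\}\d\mu(x)\d\nu(y),
\]
and abbreviate $I(\mu)\coloneqq I(\mu,\mu)$ and $J_c(\mu)\coloneqq J_c(\mu,\mu)$.

The following facts are classical, see \cite{Landkof}.
For probability measures supported in a fixed ball, weak convergence is equivalent to convergence of the potentials in $L^1_{\mathrm{loc}}$.
With respect to this convergence, $J_c$ is continuous and $I$ is lower semicontinuous (lsc).
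Moreover, $J_c\uparrow I$ as $c\to\infty$.
An inequality between potentials that holds almost everywhere holds everywhere.
Newton's theorem states that $U^{\sigma_r}=\min\{G,G(r)\}$.
Finally, $\iint k_b(x-y)\d\nu\d\nu\le0$ for every compactly supported signed measure $\nu$ of total mass zero for which the integral converges absolutely.

\paragraph{Interaction Energies}
The kernel $K$ is lsc and bounded from below, and $\Delta K>0$ on $\R^d\setminus\{0\}$.
On bounded sets, we have $G\le C(1+|K|)$.
Hence $\E(\mu)<\infty$ implies $I(\mu)<\infty$ for $\mu\in\Pc$.
The next lemma reduces the convexity of $\E$ to the concavity of the truncated energies.

\begin{lemma}\label{lem:compare}
Let $\theta\in(0,1)$ and $\mu,\mu_0,\mu_1\in\Pc$ with $\E(\mu_0),\E(\mu_1)<\infty$. Assume that
\[
I(\mu)=(1-\theta)I(\mu_0)+\theta I(\mu_1),\qquad
J_c(\mu)\ge(1-\theta)J_c(\mu_0)+\theta J_c(\mu_1),\quad c\in\Lambda .
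\]
Then $\E(\mu)\le(1-\theta)\E(\mu_0)+\theta\E(\mu_1)$.
If equality holds, then $\Var(\mu)=(1-\theta)\Var(\mu_0)+\theta\Var(\mu_1)$.
\end{lemma}

\begin{proof}
Write $K=\Phi\circ G$.
Then $\Phi'(G(r))=r^{b+d-2}-r^{a+d-2}$ has a negative derivative in $r$, so that $\Phi''>0$ on $\Lambda$.
Let $D$ exceed the diameters of the three supports and set $c_0\coloneqq G(D)$.
Taylor's formula and Tonelli's theorem give, for each of the three measures,
\begin{equation}\label{eq:taylor}
2\E(\nu)=\Phi(c_0)+\Phi'(c_0)\bigl(I(\nu)-c_0\bigr)+\int_{c_0}^\infty\bigl(I(\nu)-J_c(\nu)\bigr)\Phi''(c)\d c .
\end{equation}
This proves the inequality.
Equality forces equality in the assumption on $J_c$ for almost every $c>c_0$.
The last claim follows since $|x|^2$ is also a convex function of $G$, so that $2\Var(\nu)$ has a representation of the form \eqref{eq:taylor}.
\end{proof}

We will also use the lemma with $\mu_0=\mu_1$ to compare two measures.

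\section{Explosion of Measures}\label{sec:explosion}

Let $\mu\in\Pc$ be supported in $B_R$ and let $h=G(r)\in\Lambda$.
The function $\min\{U^\mu,h\}$ is superharmonic and coincides with $U^\mu$ outside $B_{R+r}$.
Hence there is a unique $\mu^h\in\Pc$ with
\begin{equation}\label{eq:explosion}
U^{\mu^h}=\min\{U^\mu,h\},\qquad\supp\mu^h\subset B_{R+r}.
\end{equation}
We call $\mu^h$ the \emph{explosion} of $\mu$ to the level $h$.
It equals $\mu$ for $h\ge\sup U^\mu$.
As $h$ decreases, the mass in $\{U^\mu>h\}$ is swept to the boundary of this set.
In particular, a Dirac measure explodes into spheres, $\delta_0^h=\sigma_r$.
For smooth $f$, Green's formula gives $\omega\int f\d(\mu^h-\mu)=\int(U^\mu-h)_+\,\Delta f\d x$.
By mollification, it follows that
\begin{equation}\label{eq:balayage}
\int f\d\mu^h\ge\int f\d\mu\qquad\text{for all continuous subharmonic }f .
\end{equation}
All convexity statements of this paper come from the following proposition, which is proved in Appendix~\ref{app:concave}.

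\begin{proposition}\label{prop:concave}
For all $\mu,\nu\in\Pc$, the function $(h,h',c)\mapsto J_c(\mu^h,\nu^{h'})$ is concave on $\Lambda^3$.
\end{proposition}

Exploding a density as a whole would destroy its radial distribution of mass.
Therefore, we first split it into layers.

\begin{lemma}\label{lem:layers}
Let $\rho\in\Pc$ have a bounded density and let $N\ge2$.
Then there are probability densities $\eta_1,\dots,\eta_N$ with $\rho=\frac1N\sum_i\eta_i$ such that $h_i\coloneqq\max U^{\eta_i}$ fulfills
\begin{equation}\label{eq:layers}
U^{\eta_i}=h_i\quad\eta_j\text{-a.e.}\qquad\text{for all }i<j .
\end{equation}
\end{lemma}

\begin{proof}
Let $i<N$ and suppose that $\eta_1,\dots,\eta_{i-1}$ have been chosen such that $\nu\coloneqq N\rho-\sum_{l<i}\eta_l\ge0$.
The probability densities $\eta\le\nu$ form a nonempty, weak-$*$ compact subset of $L^\infty$ on which $I$ is continuous.
Let $\eta_i$ be a minimizer of $I$ on this set.
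Its potential is continuous, and we denote by $h$ its maximum on $\supp\eta_i$.
Since $U^{\eta_i}$ is harmonic elsewhere and tends to $\inf\Lambda$ at infinity, we have $h=h_i$.

Assume that $U^{\eta_i}<h$ on a subset of $\{\eta_i<\nu\}$ of positive measure.
Moving a small amount of mass to this subset from points where $U^{\eta_i}$ is close to $h$ would decrease $I$ to first order.
Thus $U^{\eta_i}=h_i$ holds $(\nu-\eta_i)$-a.e.
All later layers are taken from $\nu-\eta_i$, and we let $\eta_N$ be the final remainder.
\end{proof}

In the proof, the remainder $\nu'=\nu-\eta_i$ satisfies $U^{\nu'}-U^\nu\ge-h_i$ on $\R^d$, with equality on $\supp\nu'$.
These are the optimality conditions for an equilibrium measure as used in \cite{HGBS}, now with the external field $-U^\nu$ in place of a quadratic one.

\section{Descent Curves}\label{sec:descent}

We explode the layers simultaneously and divide out the dilation factor
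\[
\lambda(t)\coloneqq\begin{cases}(1+(d-2)t)^{1/(d-2)},&d\ge3,\\ \mathrm e^t,&d=2.\end{cases}
\]
Letting the number of layers tend to infinity gives the following theorem, which is proved in Appendix~\ref{app:curve}.
Rational times are sufficient for our purposes.

\begin{theorem}\label{thm:curve}
Let $\rho\le M<\infty$ be a probability density supported in $B_R$.
Then there are probability measures $\gamma_t$, $t\in\mathbb Q_{\ge0}$, with $\gamma_0=\rho$, and a radial probability measure $\rho^\#$, all supported in $B_{2R}$, with the following properties.
\begin{enumerate}[\upshape(i)]
\item We have $\gamma_t\to\rho^\#$ weakly as $t\to\infty$, and $\rho^\#\le M$.
\item It holds $I(\gamma_t)=I(\rho^\#)=I(\rho)$.
For every $c\in\Lambda$, the function $t\mapsto J_c(\gamma_t)$ is concave and nondecreasing.
\item For all continuous subharmonic $f$, we have $\int f\d\gamma_t\ge\int f(x/\lambda(t))\d\rho(x)$.
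Moreover, $U^{\gamma_t}-U^\rho=O(t)$ as $t\to0$, uniformly on every ball.
\item The number $S\coloneqq\int|x|^2\d(\rho-\rho^\#)$ is nonnegative.
For all $\varphi\in C_c^\infty(\R^d)$, it holds
\[
\Bigl|\int\varphi\d(\rho-\rho^\#)\Bigr|\le C_\varphi\,\Omega(S),\qquad\Omega(s)\coloneqq s^{1/2}+s^{1/(2d+2)},
\]
where $C_\varphi$ depends only on $\varphi$ and $d$.
\end{enumerate}
\end{theorem}

By (ii) and Lemma~\ref{lem:compare}, the function $t\mapsto\E(\gamma_t)$ is convex and nonincreasing.
The endpoint of the curve provides a symmetrization which lowers the energy.

\begin{corollary}\label{cor:sym}
Let $\rho\in\Pc$ have finite energy and barycenter $0$.
If $\rho$ is not radial, then there is a radial $\rho^\#\in\Pc$ with $\E(\rho^\#)<\E(\rho)$.
If $\rho\le M$, then also $\rho^\#\le M$.
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:curve} to $\rho*\zeta_\eps$ and let $\rho^\#$ be a weak limit point of $(\rho*\zeta_\eps)^\#$ as $\eps\to0$.
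Then $\rho^\#$ is radial and inherits any density bound of $\rho$.
Property (iv) and the inequalities $J_c(\rho)\le J_c(\rho^\#)$ pass to the limit.
Since $G*\zeta_\eps*\zeta_\eps\le G$ and $I$ is lsc, we have $I(\rho^\#)\le I(\rho)$, and $c\to\infty$ shows equality.
As $\rho\ne\rho^\#$, property (iv) gives $\Var(\rho)-\Var(\rho^\#)=S>0$.
Now Lemma~\ref{lem:compare} yields $\E(\rho^\#)<\E(\rho)$.
\end{proof}

\section{Minimizers}\label{sec:min}

It remains to compare radial measures.
A radial $\mu\in\Pc$ with $I(\mu)<\infty$ can be written as $\mu=\int_0^1\sigma_{r(s)}\d s$ with a nondecreasing function $r\colon(0,1)\to(0,\infty)$.
We describe $\mu$ by $\xi\coloneqq G\circ r$.
For two such measures $\mu_0,\mu_1$ and $\theta\in[0,1]$, let $\mu_\theta$ be the radial measure that belongs to $\xi_\theta\coloneqq(1-\theta)\xi_0+\theta\xi_1$.

\begin{lemma}\label{lem:radial}
Let $\mu_0\ne\mu_1$ be radial measures in $\Pc$ of finite energy. Then, for $\theta\in(0,1)$,
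\[
\E(\mu_\theta)<(1-\theta)\E(\mu_0)+\theta\E(\mu_1),\qquad
|U^{\mu_\theta}-U^{\mu_0}|\le\theta\|\xi_1-\xi_0\|_{L^1(0,1)} .
\]
If $\mu_0,\mu_1\le M$, then $\mu_\theta\le M$.
\end{lemma}

\begin{proof}
By Newton's theorem, $U^\mu=\int_0^1\min\{G,\xi(s)\}\d s$, which gives the second estimate.
Since $\xi$ is nonincreasing, we further obtain
\[
I(\mu)=2\int_0^1s\,\xi(s)\d s,\qquad
J_c(\mu)=\int_0^1\!\!\int_0^1J_c\bigl(\delta_0^{\xi(s)},\delta_0^{\xi(s')}\bigr)\d s\d s',\qquad
\Var(\mu)=\int_0^1G^{-1}(\xi(s))^2\d s .
\]
The first expression is linear in $\xi$, the second is concave by Proposition~\ref{prop:concave}, and the third is strictly convex.
Thus Lemma~\ref{lem:compare} gives the first estimate.

The bound $\mu\le M$ is equivalent to $r(s')^d-r(s)^d\ge(s'-s)/(M|B_1|)$ for all $s<s'$.
Now $r_\theta^d$ is the weighted power mean of $r_0^d$ and $r_1^d$ with exponent $(2-d)/d\le0$.
Such a mean is monotone and superadditive, so that it inherits this inequality.
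\end{proof}

\begin{theorem}\label{thm:min}
Assume \eqref{eq:range}.
\begin{enumerate}[\upshape(i)]
\item Up to translations, $\E$ has exactly one minimizer $\rho_*$ among all probability measures on $\R^d$.
It is compactly supported and radial about its barycenter.
\item If $a>0$, then the same holds among the probability densities bounded by $M$, for every $M>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (i), it is known that for all $-d<b<a$ a minimizer exists and that every minimizer has compact support \cite{CCP}.

In case (ii), we have $K(x)\to\infty$ as $|x|\to\infty$.
Hence minimizing sequences are tight up to translations, and a minimizer $\rho$ exists by lower semicontinuity.
Moving mass from $\{\rho>0\}$ to a fixed bounded subset of $\{\rho<M\}$ shows that $K*\rho$ is essentially bounded on $\{\rho>0\}$.
Since $K*\rho$ tends to infinity at infinity, $\rho$ has compact support.

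In both cases, every minimizer is radial about its barycenter by Corollary~\ref{cor:sym}.
By Lemma~\ref{lem:radial}, there is at most one radial minimizer.
\end{proof}

Part (ii) covers the flocking model of \cite{BCT,FL18} for all masses, since the mass and the density bound can be exchanged by scaling.
From now on, $\rho_*$ is centered at the origin.

\section{Steady States}\label{sec:steady}

\begin{definition}\label{def:steady}
A bounded probability density $\rho$ with compact support is a \emph{steady state} if $K*\rho$ belongs to $C^1(\R^d)\cap W^{2,1}_{\mathrm{loc}}(\R^d)$ and $\nabla K*\rho=0$ on $\supp\rho$.
\end{definition}

No assumption is made on the shape or the connectedness of the support.
For $b=2-d$, the regularity of $K*\rho$ is automatic, because its Laplacian $\Delta k_a*\rho-\omega\rho$ is locally bounded.

The curves from Theorem~\ref{thm:curve} need not be induced by square integrable velocity fields.
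We therefore estimate their first variation through the potentials.
The following lemma is proved in Appendix~\ref{app:variation}.

\begin{lemma}\label{lem:variation}
Let $\rho\in\Pc$ have a bounded density.
For $t$ in a set of positive numbers accumulating at $0$, let $\mu_t$ be probability measures of finite energy which are supported in a fixed ball.
If $U^{\mu_t}-U^\rho=O(t)$ uniformly on every ball, then
\[
\E(\mu_t)-\E(\rho)\ge\int K*\rho\d(\mu_t-\rho)-o(t)\qquad\text{as }t\to0 .
\]
\end{lemma}

\begin{theorem}\label{thm:steady}
Assume \eqref{eq:range}. Then every steady state is a translate of $\rho_*$.
\end{theorem}

\begin{proof}
Let $\rho$ be a steady state with barycenter $0$ and set $\phi\coloneqq K*\rho$.
The weak derivative of a Sobolev function vanishes a.e.\ on its zero set, so that $\Delta\phi=0$ a.e.\ on $\supp\rho$.
Outside the support, we have $\Delta\phi=\Delta K*\rho>0$.
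Hence $\phi$ is subharmonic on $\R^d$.

\textbf{Step 1: $\rho$ is radial.}
Let $\gamma_t$ be the curve from Theorem~\ref{thm:curve}.
Since $\nabla\phi$ is continuous and vanishes on $\supp\rho$, property (iii) gives
\[
\int\phi\d(\gamma_t-\rho)\ge\int\bigl(\phi(x/\lambda(t))-\phi(x)\bigr)\d\rho(x)=o(t).
\]
By Lemma~\ref{lem:variation}, we get $\E(\gamma_t)\ge\E(\rho)-o(t)$.
As $t\mapsto\E(\gamma_t)$ is convex and nonincreasing, it must be constant.
Lemma~\ref{lem:compare} now shows that $\Var(\gamma_t)=\Var(\rho)$ for all $t$.
Letting $t\to\infty$, we obtain $S=0$, and thus $\rho=\rho^\#$ by property (iv).

\textbf{Step 2: $\rho$ is minimal.}
Since $\phi$ is radial and subharmonic, $r^{d-1}\phi'(r)$ is nondecreasing.
It vanishes at $r=0$ and at the outer radius of $\supp\rho$.
Consequently, $\phi$ attains its global minimum at every point of $\supp\rho$.

Let $\mu_1\ne\rho$ be a bounded radial density in $\Pc$, and let $\mu_\theta$ be the interpolation of Section~\ref{sec:min} with $\mu_0=\rho$.
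Then $\int\phi\d(\mu_\theta-\rho)\ge0$.
Moreover, $\xi_0,\xi_1\in L^1(0,1)$, because they are bounded from below and their integrals equal $U^\rho(0)$ and $U^{\mu_1}(0)$.
Lemmas~\ref{lem:radial} and~\ref{lem:variation} yield
\[
\theta\bigl(\E(\mu_1)-\E(\rho)\bigr)\ge\E(\mu_\theta)-\E(\rho)\ge-o(\theta),
\]
so that $\E(\rho)\le\E(\mu_1)$.
In particular, $\E(\rho)\le\E(\rho_**\zeta_\eps)$ for all $\eps>0$.
On bounded sets, we have $|K*\zeta_\eps*\zeta_\eps|\le C(1+|K|)$ uniformly in $\eps\le1$.
Hence $\E(\rho)\le\E(\rho_*)$ by dominated convergence, and $\rho=\rho_*$ by Theorem~\ref{thm:min}.
\end{proof}

For $b=2-d$, the theorem shows in particular that the equilibrium constructed in \cite{FHK,FH} is the global minimizer $\rho_*$.

\section{Wasserstein Gradient Flows}\label{sec:flow}

In this section, let $b=2-d$.
By a \emph{solution} of \eqref{eq:flow}, we mean a weakly continuous curve $(\rho_t)_{t\ge0}$ of probability densities which fulfills \eqref{eq:flow} in the sense of distributions, and whose densities and supports are bounded on bounded time intervals.
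For the existence theory, we refer to \cite{FHK,FH,BCY}.
The following theorem applies to every solution in this class.
Its proof is given in Appendix~\ref{app:flow}.

\begin{theorem}\label{thm:flow}
Let $b=2-d<a$, and let $(\rho_t)_{t\ge0}$ be a solution of \eqref{eq:flow} such that $\rho_0$ has barycenter $0$.
Denote by $W_2$ the Wasserstein distance.
\begin{enumerate}[\upshape(i)]
\item If $a>1$, then $W_2(\rho_t,\rho_*)\to0$ as $t\to\infty$.
\item If $0\le a\le1$, then there are $z(t)\in\R^d$ such that $\rho_t(\cdot+z(t))\to\rho_*$ weakly as $t\to\infty$.
\item For every $a>2-d$, we have $W_2(\rho_t,\rho_*)\to0$ provided that $\bigcup_{t\ge0}\supp\rho_t$ is bounded.
\end{enumerate}
\end{theorem}

\begin{remark}
Conditions for the confinement assumed in {\upshape(iii)} are given in \cite{BCY}.
For $a<0$, the kernel is bounded at infinity, and our argument does not exclude that the solution splits into parts which drift apart.
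The proof provides no rate of convergence.
\end{remark}

\appendix

\section{Proof of Proposition~\ref{prop:concave}}\label{app:concave}

We show for smooth densities $\mu_1,\mu_2,\mu_3\in\Pc$ that
\[
T(h_1,h_2,h_3)\coloneqq\bigl(G*\mu_1^{h_1}*\mu_2^{h_2}*\mu_3^{h_3}\bigr)(0)
\]
is concave on $\Lambda^3$.
This implies the proposition as follows.
Choose $\mu_1=\mu*\zeta_\eps$, let $\mu_2$ be the reflection of $\nu*\zeta_\eps$ at the origin, and set $\mu_3=\zeta_\eps$.
For $c\le G(\eps)$, we have $\min\{U^{\mu_3},c\}=\min\{G,c\}$, and hence
\[
T(h,h',c)=J_c\bigl((\mu*\zeta_\eps)^h,(\nu*\zeta_\eps)^{h'}\bigr).
\]
As $\eps\to0$, the potentials of these two measures converge in $L^1_{\mathrm{loc}}$ by \eqref{eq:explosion}.
Thus the right-hand side converges to $J_c(\mu^h,\nu^{h'})$.

The function $T$ is continuous, since $h\mapsto\mu_i^h$ is weakly continuous and $U^{\mu_3^h}$ is jointly continuous in $h$ and $x$.
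It is therefore enough to prove that its mollifications are concave.
Let $\chi\in C_c^\infty(-\eps,\eps)$ be an even probability density and set $\Theta(s)\coloneqq\int\min\{s,\tau\}\chi(\tau)\d\tau$.
Then $\Theta'\ge0$, $\Theta''=-\chi$, and $\Theta(s)=s$ for $s\le-\eps$.
For $u=U^{\mu_i}$ and $h-\eps\in\Lambda$, the measure $\int\mu_i^{h+\tau}\chi(\tau)\d\tau$ has the potential $V\coloneqq h+\Theta(u-h)$.
We introduce the smooth, compactly supported functions
\begin{align*}
m&\coloneqq-\Delta V=\chi(u-h)|\nabla u|^2+\omega\,\Theta'(u-h)\,\mu_i,
&\psi&\coloneqq\partial_hV=1-\Theta'(u-h),\\
j&\coloneqq\nabla\psi=\chi(u-h)\nabla u,
&n&\coloneqq-\partial_h\psi=\chi(u-h).
\end{align*}
They satisfy
\begin{equation}\label{eq:donaldson}
G*m=\omega V,\qquad\partial_hm=-\Delta\psi,\qquad m,n\ge0,\qquad|j|^2\le mn .
\end{equation}
We add the index $i$ to these functions and evaluate them at the level $h_i$.
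Up to a positive factor, the mollification of $T$ by $\chi\otimes\chi\otimes\chi$ equals $F\coloneqq\omega^{-1}(G*m_1*m_2*m_3)(0)$.
By \eqref{eq:donaldson}, we have $\partial_{h_1}F=(\psi_1*m_2*m_3)(0)$, and hence
\[
\partial_{h_1}^2F=-(n_1*m_2*m_3)(0),\qquad
\partial_{h_1}\partial_{h_2}F=-\sum_{k=1}^d(\partial_k\psi_1*\partial_k\psi_2*m_3)(0).
\]
The other second derivatives follow by symmetry.
Thus, for $\theta\in\R^3$,
\[
\theta^{\mathrm T}\nabla^2F\,\theta=-\iint Q\d x_1\d x_2,\qquad
Q\coloneqq\sum_{(i,k,l)}\bigl(\theta_i^2\,n_im_km_l+2\theta_i\theta_k\,(j_i\cdot j_k)\,m_l\bigr).
\]
Here the sum runs over the cyclic permutations of $(1,2,3)$, the functions with index $i$ are evaluated at $x_i$, and $x_3=-x_1-x_2$.
Where all $m_i$ are positive, \eqref{eq:donaldson} gives
\[
Q\ge m_1m_2m_3\Bigl|\sum_{i=1}^3\theta_i\frac{j_i}{m_i}\Bigr|^2\ge0 .
\]
Where some $m_i$ vanishes, $j_i$ vanishes as well.
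Then all mixed terms are zero, and again $Q\ge0$.
Hence $F$ is concave. \hfill$\Box$

\section{Proof of Theorem~\ref{thm:curve}}\label{app:curve}

\textbf{Step 1: Estimates for the layers.}
Let $\eta_i$ and $h_i=G(r_i)$ be given by Lemma~\ref{lem:layers}.
From $h_i\ge U^{\eta_i}(0)\ge G(R)$, we get $r_i\le R$.
Since $\eta_i\le NM$, we have
\[
h_i\le G(\eps)+NM\int(G-G(\eps))_+\d x=G(\eps)+CNM\eps^2\qquad\text{for all }\eps>0 .
\]
Thus $\max_i|h_i|=o(N)$ as $N\to\infty$.
Together with \eqref{eq:layers} and $I(\eta_i)\ge G(2R)$, this gives
\begin{equation}\label{eq:mutual}
\min\{h_i,h_j\}\le I(\eta_i,\eta_j)\quad\text{for }i\ne j,\qquad h_i\le I(\eta_i)+o(N),
\end{equation}
uniformly in $i$.
Moreover, $\sum_{i<N}h_i=\int(NU^\rho-U^{\eta_N})\d\eta_N$ by \eqref{eq:layers}, so that
\begin{equation}\label{eq:average}
\frac1N\sum_ih_i\le\max U^\rho+o(1).
\end{equation}

\textbf{Step 2: Construction of the curve.}
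Write $\lambda=\lambda(t)$.
We have $G(\lambda x)=g_t(G(x))$ with the increasing affine map $g_t(h)\coloneqq h/(1+(d-2)t)$ for $d\ge3$ and $g_t(h)\coloneqq h-t$ for $d=2$.
We define
\[
\eta_{i,t}\coloneqq(\lambda^{-1}\Id)_\#\,\eta_i^{g_t(h_i)}=\bigl((\lambda^{-1}\Id)_\#\eta_i\bigr)^{h_i},
\qquad
\gamma^N_t\coloneqq\frac1N\sum_i\eta_{i,t},\qquad\gamma^N_\infty\coloneqq\frac1N\sum_i\sigma_{r_i}.
\]
The two expressions for $\eta_{i,t}$ agree because they have the same potential.
We have $\eta_{i,0}=\eta_i$, and all these measures are supported in $B_{2R}$ by \eqref{eq:explosion}.
Along a diagonal subsequence, $\gamma_t^N$ converges weakly to some $\gamma_t$ for every $t\in\mathbb Q_{\ge0}$, and $\gamma_\infty^N$ converges weakly to a radial measure $\rho^\#$.

For every ball $B$, the second expression for $\eta_{i,t}$ shows that
\[
\|U^{\eta_{i,t}}-U^{\sigma_{r_i}}\|_{L^1(B)}\le\sup_{|y|\le R/\lambda}\|G(\cdot-y)-G\|_{L^1(B)} .
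\]
The right-hand side is independent of $i$ and $N$ and tends to $0$ as $t\to\infty$.
Hence $\eta_{i,t}\to\sigma_{r_i}$ and $\gamma_t\to\rho^\#$ weakly.

\textbf{Step 3: Property (ii).}
Fix $i,j$ and $c$.
Let $T(h,h',c')\coloneqq J_{c'}(\eta_i^h,\eta_j^{h'})$ and $\mathbf h\coloneqq(h_i,h_j,c)$.
By scaling, we have
\[
J_c(\eta_{i,t},\eta_{j,t})=\begin{cases}\ell\,T(\mathbf h/\ell)\ \text{ with }\ell=1+(d-2)t,&d\ge3,\\ t+T(\mathbf h-(t,t,t)),&d=2.\end{cases}
\]
Both expressions are concave in $t\in[0,\infty)$ by Proposition~\ref{prop:concave}.
They are bounded from below by $\min\{G(4R),c\}$ and hence nondecreasing.
In particular,
\begin{equation}\label{eq:pair}
J_c(\eta_i,\eta_j)\le J_c(\sigma_{r_i},\sigma_{r_j}).
\end{equation}
Summing over $i,j$ and letting $N\to\infty$ proves the claim on $J_c(\gamma_t)$.

Next, $U^{\eta_{i,t}}\le h_i$ implies $I(\eta_{i,t},\eta_{j,t})\le\min\{h_i,h_j\}=I(\sigma_{r_i},\sigma_{r_j})$.
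By \eqref{eq:mutual}, we get $I(\gamma_t^N)\le I(\rho)+o(1)$ for all $t\in[0,\infty]$.
Therefore, $I(\gamma_t)\le I(\rho)$ and $I(\rho^\#)\le I(\rho)$.
The reverse inequalities follow from $J_c(\rho)\le J_c(\gamma_t)\le J_c(\rho^\#)$ as $c\to\infty$.

\textbf{Step 4: Property (iii).}
The inequality for subharmonic $f$ follows by applying \eqref{eq:balayage} to $f(\cdot/\lambda)$ and each layer.
The measure $\hat\gamma^N_t\coloneqq(\lambda\Id)_\#\gamma_t^N$ fulfills
\[
0\le U^\rho-U^{\hat\gamma_t^N}\le\frac1N\sum_i\bigl(h_i-g_t(h_i)\bigr)\le Ct,
\]
where $C$ is independent of $N$ by \eqref{eq:average}.
This estimate passes to $\hat\gamma_t\coloneqq(\lambda\Id)_\#\gamma_t$.
Since $U^{\gamma_t}(x)=g_t^{-1}(U^{\hat\gamma_t}(\lambda x))$ and $U^\rho$ is Lipschitz continuous, we obtain $U^{\gamma_t}-U^\rho=O(t)$ on every ball.

\textbf{Step 5: Property (iv).}
Consider a layer $\eta=\eta_i$ and set $r\coloneqq r_i$ and $S_i\coloneqq\int|x|^2\d\eta-r^2$.
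The function $q(s)\coloneqq s^2-r^2+2r^d(G(s)-G(r))$ fulfills $q(r)=q'(r)=0$ and $q''\ge2$, so that $q(s)\ge(s-r)^2$.
As $\int G\d\eta=U^\eta(0)\le G(r)$, we conclude that
\[
\int(|x|-r)^2\d\eta(x)\le S_i .
\]
In particular, $S_i\ge0$ and
\[
\Bigl|\int\varphi\d(\eta-\sigma_r)\Bigr|\le\|\nabla\varphi\|_\infty\bigl(2r+S_i^{1/2}\bigr).
\]
On the other hand, $I(\eta)\le G(r)$ and Newton's theorem yield
\[
\omega^{-1}\|\nabla U^{\eta-\sigma_r}\|_{L^2}^2=I(\eta-\sigma_r)\le2\int\bigl(G(r)-G(x)\bigr)_+\d\eta(x)\le2r^{1-d}S_i^{1/2},
\]
and hence
\[
\Bigl|\int\varphi\d(\eta-\sigma_r)\Bigr|\le C\|\nabla\varphi\|_{L^2}\,r^{(1-d)/2}S_i^{1/4}.
\]
We use the first bound if $r\le S_i^{1/(2d+2)}$ and the second one otherwise.
This gives $|\int\varphi\d(\eta_i-\sigma_{r_i})|\le C_\varphi\Omega(S_i)$.
Averaging over $i$, using the concavity of $\Omega$, and letting $N\to\infty$ proves (iv).

\textbf{Step 6: The density bound.}
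Let $A\coloneqq\{r'<|x|<r''\}$ be an annulus, or a ball if $r'<0$, and let $A_\eps$ be its $\eps$-neighborhood.
We sum over the indices with $r'<r_i<r''$ to define
\[
\nu\coloneqq\frac1N\sum\eta_i\le M,\qquad\nu'\coloneqq\frac1N\sum\sigma_{r_i}.
\]
Both measures have the mass $m_N\coloneqq\gamma_\infty^N(A)$.
The kernel $\kappa\coloneqq(G-G(\eps))_+$ has the Fourier transform $\omega(1-\hat\sigma_\eps(\xi))/|\xi|^2\ge0$.
Thus its bilinear form $\langle\cdot,\cdot\rangle_\kappa=I-J_{G(\eps)}$ is positive semidefinite.
By \eqref{eq:mutual} and \eqref{eq:pair},
\[
\langle\nu',\nu'\rangle_\kappa\le\langle\nu,\nu\rangle_\kappa+o(1)\le M\|\kappa\|_{L^1}m_N+o(1).
\]
Further, we have $\langle\nu',1_{A_\eps}\rangle_\kappa=\|\kappa\|_{L^1}m_N$ and $\langle1_{A_\eps},1_{A_\eps}\rangle_\kappa\le\|\kappa\|_{L^1}|A_\eps|$.
The Cauchy--Schwarz inequality gives $m_N^2\le M|A_\eps|m_N+o(1)$.
Letting first $N\to\infty$ and then $\eps\to0$, we obtain $\rho^\#(A)\le M|A|$.
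Since $\rho^\#$ is radial, this means $\rho^\#\le M$. \hfill$\Box$

\section{Proof of Lemma~\ref{lem:variation}}\label{app:variation}

Set $\nu_t\coloneqq\mu_t-\rho$.
Expanding the energy and dropping the nonnegative contribution of $-k_b$ to the quadratic term, we get
\[
\E(\mu_t)-\E(\rho)\ge\int K*\rho\d\nu_t+\frac12\iint k_a(x-y)\d\nu_t\d\nu_t .
\]
We multiply $k_a$ by a smooth, compactly supported function which equals $1$ on a sufficiently large ball.
This does not change the last integral.
Since $a>2-d$, the resulting kernel $\tilde k$ can be written as $\tilde k=G*w$, where $w\coloneqq-\Delta\tilde k/\omega$ is an even, compactly supported $L^1$ function.
The potentials of $\rho$ and $\mu_t$ are locally bounded.
By Fubini's theorem, there is hence a fixed ball $B$ such that
\[
\Bigl|\iint\tilde k(x-y)\d\nu_t\d\nu_t\Bigr|=\Bigl|\int_BU^{\nu_t}\,(w*\nu_t)\d x\Bigr|\le Ct\,\|w*\nu_t\|_{L^1}.
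\]
The measures $\nu_t$ have total variation at most $2$ and converge weakly to $0$.
Approximating $w$ in $L^1$ by continuous, compactly supported functions, we see that $\|w*\nu_t\|_{L^1}\to0$. \hfill$\Box$

\section{Proof of Theorem~\ref{thm:flow}}\label{app:flow}

We have $\nabla\cdot v_t=\omega\rho_t-f_t$ with $f_t\coloneqq(a+d-2)|\cdot|^{a-2}*\rho_t$, and this function is locally bounded.
Since $v_t$ is a gradient, it is locally log-Lipschitz and belongs to $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$, locally uniformly in $t$.
It is also continuous in $(t,x)$.
By the superposition principle \cite[Thm~8.2.1]{AGS} and Osgood's uniqueness theorem, $\rho_t=(X_t)_\#\rho_0$, where $X_t$ is the flow of $v_t$.
It follows that the barycenter is conserved and that
\begin{equation}\label{eq:dissipation}
\E(\rho_T)+\int_0^T\mathcal D(\rho_t)\d t=\E(\rho_0),\qquad\mathcal D(\rho)\coloneqq\int|\nabla K*\rho|^2\d\rho .
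\end{equation}
Let $M_T\coloneqq\sup_{t\le T}\|\rho_t\|_\infty$, and let $R_T$ be the smallest radius with $\supp\rho_t\subset B_{R_T}$ for all $t\le T$.
The constants below do not depend on $T$.

\textbf{Step 1: Bound on the density.}
Let $L\ge M_0$ be such that $f_t\le\omega L$ on $\supp\rho_t$ for $t\le T$, and set $\beta(s)\coloneqq(s-L)_+^2$.
The renormalization property \cite{DL} gives
\[
\frac{\mathrm d}{\mathrm dt}\int\beta(\rho_t)\d x=\int\bigl(\rho_t\beta'(\rho_t)-\beta(\rho_t)\bigr)(f_t-\omega\rho_t)\d x\le0,
\]
so that $M_T\le L$.
For $a\le2$, we have $f_t\le CM_T^{(2-a)/d}$ with $(2-a)/d<1$.
For $a>2$, we have $f_t\le CR_T^{a-2}$ on the support.
In both cases, we obtain
\begin{equation}\label{eq:density}
M_T\le C(1+R_T)^{(a-2)_+}.
\end{equation}

\textbf{Step 2: Bound on the support for $a>1$.}
If $R_T>R_0$, then some trajectory reaches a point $x=R_Te$, $|e|=1$, at a time $t\in(0,T]$, and $e\cdot v_t(x)\ge0$.
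The function $y\mapsto e\cdot(x-y)$ is nonnegative on $\supp\rho_t$ and has the mean $R_T$.
Using Jensen's inequality for $a\ge2$ and $|x-y|\le2R_T$ for $a<2$, we get
\[
e\cdot(\nabla k_a*\rho_t)(x)=\int|x-y|^{a-2}\,e\cdot(x-y)\d\rho_t(y)\ge cR_T^{a-1}.
\]
On the other hand, $|\nabla U^{\rho_t}|\le CM_T^{1-1/d}$.
By \eqref{eq:density}, this implies $cR_T^{a-1}\le C(1+R_T)^{(a-2)_+}$.
Since $a-1>(a-2)_+$, the radius $R_T$ is bounded, and (i) reduces to (iii).

\textbf{Step 3: Part (iii).}
By \eqref{eq:density}, the solution stays in a set of uniformly bounded densities supported in a fixed ball.
This set is weakly compact, and $\E$ and $\mathcal D$ are continuous on it.
By \eqref{eq:dissipation}, there are times $t_n\to\infty$ such that $\rho_{t_n}$ converges to some $\rho$ with $\mathcal D(\rho)=0$.
Then $\rho$ is a steady state with barycenter $0$, and $\rho=\rho_*$ by Theorem~\ref{thm:steady}.
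Since the energy is monotone, $\E(\rho_t)\to\E(\rho_*)$.
By Theorem~\ref{thm:min}, every limit point of $\rho_t$ equals $\rho_*$.
The supports are bounded, so that the convergence also holds in $W_2$.

\textbf{Step 4: Part (ii).}
Let $0\le a\le1$.
By \eqref{eq:density}, we have $\rho_t\le M$ for some $M$ and all $t$.
The field $\nabla K(z)=(|z|^{a-2}-|z|^{-d})z$ is the sum of a bounded Lipschitz field and a field of arbitrarily small $L^1$ norm.
Hence $v_t$ is uniformly bounded, and $t\mapsto\rho_t$ is Lipschitz continuous in the bounded Lipschitz metric.
For the same reason, $\mathcal D$ is uniformly continuous in this metric on the probability densities bounded by $M$.
Thus $t\mapsto\mathcal D(\rho_t)$ is uniformly continuous.
It is integrable by \eqref{eq:dissipation} and therefore tends to $0$.

Choose $z(t)$ with $(K*\rho_t)(z(t))\le2\E(\rho_0)$.
Since $K$ is bounded from below and tends to infinity at infinity, the densities $\rho_t(\cdot+z(t))$ are tight.
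Every limit point $\rho$ as $t\to\infty$ fulfills
\[
\rho\le M,\qquad\int|x|^a\d\rho<\infty,\qquad\nabla K*\rho=0\ \text{ on }\supp\rho .
\]
We show that $\rho$ has compact support.
Then it is a translate of $\rho_*$ by Theorem~\ref{thm:steady}, and (ii) follows after adjusting $z(t)$.

Let $m(R)\coloneqq\rho(\R^d\setminus B_R)$ and fix $L\ge1$ with $m(L)\le\frac12$.
For $R\ge4L$, the field $Y(x)\coloneqq(1-R/|x|)_+\,x$ is monotone, $1$-Lipschitz, and zero on $B_R$.
We test $\nabla K*\rho=0$ with bounded $1$-Lipschitz truncations of $Y$ and symmetrize.
Since $|x-y|^a+|x-y|^{2-d}$ is integrable with respect to $\rho\otimes\rho$, dominated convergence gives
\[
\iint\bigl(|x-y|^{a-2}-|x-y|^{-d}\bigr)\,(x-y)\cdot\bigl(Y(x)-Y(y)\bigr)\d\rho(x)\d\rho(y)=0 .
\]
The integrand can be negative only if $|x-y|<1$ and $|x|,|y|>R-1$.
There it is at least $-|x-y|^{2-d}$, so that $\rho\le M$ bounds the negative part of the integral by $Cm(R-1)^{1+2/d}$.
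For $|x|>2R$ and $|y|\le L$, the integrand is at least $c|x|^a\ge c$.
Consequently,
\[
m(2R)\le C\,m(R/2)^{1+2/d},\qquad R\ge4L .
\]
As $m(R)\to0$, iteration shows that $m(R)$ decays faster than every power of $R$.

Finally, let $x\in\supp\rho$ with $|x|=R\ge4L$, and consider the radial component of $(\nabla K*\rho)(x)=0$.
The mass in $B_{R/2}$ contributes at least $cR^{a-1}$ to it.
The remaining mass contributes at most $Cm(R/2)^{1/d}$ in absolute value.
This is impossible for large $R$, so that $\supp\rho$ is bounded. \hfill$\Box$

\end{document}
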